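\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title[Scattering for critical waves]{Scattering for Critical Waves on
Manifolds with Weak Trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all finite energy solutions of the defocusing equation
$\partial_t^2u-\Delta_gu+u^5=0$ are global and scatter on a large class of
three-dimensional manifolds which are Euclidean outside a compact set. The
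manifold may be non-trapping, with or without boundary, or it may have empty
boundary and a thin trapped set, such as one hyperbolic closed geodesic. We
assume that the geodesics leaving a point do not refocus on a set of
directions of positive measure. We make no assumption of smallness, symmetry
or star-shapedness.

The main step is a Liouville theorem: a solution with precompact orbit is
zero. Its proof replaces the Morawetz inequality by unique continuation from
infinity and analyticity in time.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we use local energy decay for linear waves, in the weak form
obtained by Christianson \cite{Ch} in the presence of a trapped hyperbolic
orbit, to determine the long time behaviour of nonlinear waves. The nonlinear
applications in \cite{Ch} concern subcritical powers or small data. Here we
treat large data at the critical power, and prove scattering
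(Theorem~\ref{scat}). This rests on a Liouville theorem (Theorem~\ref{rigid}).

Let $(M,g)$ be a smooth connected three-dimensional Riemannian manifold with
compact, possibly empty, boundary. Suppose that the complement of a compact
set is isometric to $\{x\in\R^3:|x|>R_0\}$. Sets such as $\{|x|<R\}$ are
understood to contain that compact set. We assume that geodesics have no
contact of infinite order with $\partial M$, so that the generalized geodesic
flow of \cite{MS} is well defined and continuous. Let $\gamma_{x,\omega}$ be
the generalized geodesic leaving $x$ with unit velocity $\omega$.

Let $P=-\Delta_g$ with Dirichlet conditions. Let $\dot H^1\subset L^6$ be the
completion, in the norm $\|\nabla v\|_{L^2}$, of the test functions supported
in the interior, and set $\HH=\dot H^1\times L^2$. We write
$\mathbf u=(u,\partial_tu)$. The linear wave group on $\HH$ is $S(t)$, and
$S_1(t)f$ is the first component of $S(t)f$. We study real solutions of
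\begin{equation}\label{nlw}
\partial_t^2u+Pu+u^5=0,\qquad \mathbf u(0)=f\in\HH .
\end{equation}
A solution is required to satisfy $\mathbf u\in C(I;\HH)$ and
$u\in L^5_{\rm loc}(I;L^{10})$. It conserves the energy
$E=\frac12\|\mathbf u\|_\HH^2+\frac16\|u\|_{L^6}^6$.

The linear estimate from which we start is the following: for every
$\chi\in C_c^\infty(M)$ and every $A$,
\begin{equation}\label{decay}
\|\chi S(t)\chi f\|_\HH\le C\langle t\rangle^{-A}\|f\|_{H^{m+1}\times H^m}.
\end{equation}
We assume throughout that one of the following holds.
\begin{itemize}
\item[(a)] Every generalized geodesic leaves every compact set. In this case
\eqref{decay} is known with $m=0$, and even with an exponential rate
\cite{MS,Vai}; see also \cite[Chapter 4]{DZ}.
\item[(b)] The boundary is empty, \eqref{decay} holds for some $m$, and for
each compact $L\subset M$ there are $C,c>0$ with
\begin{equation}\label{escape}
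\sup_{x\in L}\big|\{\omega\in S_xM:\gamma_{x,\omega}([0,t])\subset L\}\big|
\le Ce^{-ct}.
\end{equation}
\end{itemize}
We say that $M$ is \emph{non-refocusing} if
\begin{equation}\label{focus}
\big|\{\omega\in S_xM:\gamma_{x,\omega}(t)=x'\}\big|=0
\quad\text{for all }x,x'\in M,\ t>0 .
\end{equation}

\subsection{The Main Results}

Our first theorem says that every solution behaves like a linear wave for
large times.

\begin{theorem}\label{scat}
Suppose $M$ satisfies \textup{(a)} or \textup{(b)} and is non-refocusing. For
every $f\in\HH$, equation \eqref{nlw} has a unique global solution. Its norm
in $L^5(\R;L^{10}(M))$ is bounded in terms of $M$ and $E$ alone, and there are
$f_\pm\in\HH$ such that
\[
\lim_{t\to\pm\infty}\|\mathbf u(t)-S(t)f_\pm\|_\HH=0 .
\]
\end{theorem}

\begin{remark}
Condition \eqref{focus} allows conjugate points. If $\partial M=\emptyset$ and
it fails, then every derivative of $\omega\mapsto\exp_x(t\omega)$ vanishes at
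some point, namely at a density point of the set in \eqref{focus}. So only a
degeneracy of infinite order is excluded. The condition is used once, in
Lemma~\ref{orth}. We do not know whether it can be removed.
\end{remark}

\begin{remark}
Estimate \eqref{decay} holds when the only trapping is a hyperbolic closed
geodesic \cite[Theorem 2]{Ch}. It also follows from \cite{NZ} for hyperbolic
trapped sets satisfying the pressure condition. In the first case a geodesic
that stays in $L$ for time $t$ starts exponentially close to the stable
manifold. Hence \eqref{escape} holds if that manifold has contact of finite
order with the spheres $S_xM$.
\end{remark}

The second theorem does not need \eqref{focus}.

\begin{theorem}\label{rigid}
Suppose $M$ satisfies \textup{(a)} or \textup{(b)}. If $u$ is a global
solution of \eqref{nlw} and $\{\mathbf u(t):t\in\R\}$ is precompact in $\HH$,
then $u=0$.
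\end{theorem}

For $M=\R^3$, Theorem~\ref{scat} is the outcome of work of Struwe \cite{St},
Grillakis \cite{Gr}, Shatah--Struwe \cite{ShS}, Bahouri--Shatah \cite{BS} and
Bahouri--G\'erard \cite{BG}. We use this case as a known result. Global
existence in Euclidean domains is due to Burq--Lebeau--Planchon \cite{BLP}.
Scattering was proved outside star-shaped obstacles by Blair--Smith--Sogge
\cite{BSS}, outside certain illuminated obstacles by Abou Shakra \cite{Ab},
and for small perturbations of the flat metric by Looi--Tohaneanu \cite{LT}.
The closest work we know is that of Lafontaine--Laurent \cite{LL}. They treat
the exterior of two strictly convex obstacles, and for more general obstacles
they reduce scattering to a rigidity statement, under a hypothesis of the same
kind as \eqref{focus}.

These scattering results use a multiplier whose commutator with the equation
has a favourable sign, at least up to controllable errors. This is a strong
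geometric restriction, and it does not follow from the absence of trapping. To
our knowledge Theorems~\ref{scat} and \ref{rigid} are new even in case (a).

The proof of Theorem~\ref{rigid} has two halves. We first show that the
closure of a precompact orbit contains a solution which is independent of time
outside a compact set. This half uses nothing about the geometry of the
compact part. Its tools are the exterior energy inequality of
Duyckaerts--Kenig--Merle \cite{DKM}, the flux estimates of \cite{St,Gr}, and a
weighted inequality in the tradition of Kato \cite{Ka}, which we apply to the
Koopman group of an invariant measure. We then show that this solution is
analytic in time, and therefore stationary everywhere. The idea of combining
analyticity in time with unique continuation comes from work on damped
equations by Hale--Raugel \cite{HR} and Joly--Laurent \cite{JL}.

Trapping forces a loss of derivatives in \eqref{decay}, which a critical
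nonlinearity cannot absorb. In \S\ref{linear} we show that the loss disappears
if decay is measured in $L^6$. This also gives Strichartz estimates without
loss; compare \cite{BGH,La}. In \S\ref{reduction} we deduce
Theorem~\ref{scat} by the method of Kenig--Merle \cite{KM}. Concentrating
waves in variable geometry were studied earlier in \cite{GG,Ib,LL}.

\section{Linear estimates}\label{linear}

Norms in $L^pL^q$ are taken first in space and then in time. For a space-time
set $D$, the norm of $u$ in $L^pL^q(D)$ is that of $\mathbf 1_Du$. On $\R^3$ we
write $\Box=\partial_t^2-\Delta$.

\begin{proposition}\label{six}
Let $\chi\in C_c^\infty(M)$, and let $f\in\HH$ be supported in a fixed compact
set. Then $\|\chi S(t)f\|_\HH\to0$ as $|t|\to\infty$, and for every $A$
\begin{equation}\label{L6}
\|\chi S_1(t)f\|_{L^6}\le C\langle t\rangle^{-A}\|f\|_\HH .
\end{equation}
\end{proposition}

The first statement follows from \eqref{decay} by density. It implies that
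$S(t)\to0$ weakly on $\HH$. In case (a), \eqref{L6} follows from
\eqref{decay} and Sobolev's inequality. For case (b) we need a lemma.

\begin{lemma}\label{kernel}
Assume \textup{(b)}. There is $c>0$ such that, for $x$ in a compact set,
$\psi$ in a bounded subset of $C_c^\infty([1/2,2])$, $0<h\le1$ and $t\in\R$,
\[
\|\chi e^{-it\sqrt P}\psi(h\sqrt P)\delta_x\|_{L^2}
\le Ch^{-3/2}(e^{-c|t|}+h^c).
\]
\end{lemma}

\begin{proof}
By complex conjugation we may take $t\ge0$. Put $U(t)=e^{-it\sqrt P}$. Choose
$R$ so that $x$, $\supp\chi$ and the non-Euclidean part of $M$ lie in
$\{|y|<R-2\}$.

We first note that outgoing waves do not return. Let $B$ be compactly
microlocalized in $\{|y|\ge R,\ y\cdot\eta>0\}$. By non-stationary phase,
$e^{-is|D|}Bv$ and its derivatives are
$O(h^\infty\langle s\rangle^{-\infty})\|v\|$ on $\{|y|\le R-1\}$ for $s\ge0$.
After a cutoff, this free wave solves the wave equation on $M$ up to an error
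$O(h^\infty)$ in $L^1L^2$. Its Cauchy data agree with those of $U(s)Bv$ up to
$O(h^\infty)$. The energy inequality gives
\begin{equation}\label{noreturn}
\sup_{s\ge0}\|\chi U(s)B\|_{L^2\to L^2}=O(h^\infty).
\end{equation}

Let $\chi_1=1$ on $\{|y|\le R\}$ be supported in $\{|y|<R+1\}$, and let
$T=10R$. A geodesic which starts in $\supp\chi_1$ and lies in $\{|y|\ge R\}$
at time $T$ is then outgoing. Let $n$ be the integer part of
$\min(t/T,c_0\log(1/h))$, and write
\[
U(t)=U(t-nT)(\chi_1U(T))^n
+\sum_{j=1}^nU(t-jT)(1-\chi_1)U(T)(\chi_1U(T))^{j-1}.
\]
For small $c_0$, Egorov's theorem holds up to time $nT$ in the symbol class
$S_{1/4}$ \cite[Chapter 11]{Zw}. Apply the identity to
$\psi(h\sqrt P)\delta_x$, whose norm is $O(h^{-3/2})$. By \eqref{noreturn},
the sum contributes $O(h^\infty)$ on $\supp\chi$. The square of the norm of
the first term is
\[
(2\pi h)^{-3}\int_{T_x^*M}|\psi(|\xi|)|^2
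\prod_{j=1}^n\chi_1\big(\gamma_{x,\xi/|\xi|}(jT)\big)^2\,d\xi+O(h^{c-3}).
\]
By \eqref{escape} this is $O(h^{-3}(e^{-cn}+h^c))$.
\end{proof}

\begin{proof}[Proof of \eqref{L6} in case \textup{(b)}]
Let $\|f\|_\HH=1$, $|t|\ge2$, $u=S_1(t)f$ and $N_0=|t|^B$, with $B$ large.
Take an even Schwartz function $\beta$ with $\beta(0)=1$ and
$\supp\hat\beta\subset[-1,1]$. The data $\beta(\sqrt P/N_0)f$ have fixed
compact support, and their norm in $H^{m+1}\times H^m$ is $O(N_0^m)$. By
\eqref{decay}, $\chi\beta(\sqrt P/N_0)u$ is $O(|t|^{-\infty})$ in $L^6$.

Split $(1-\beta(\sqrt P/N_0))u$ into dyadic spectral pieces $u_N$. Those with
$N\le N_0^{1/2}$ have sum $O(N_0^{-1/2})$ in $\dot H^1$. For $N>N_0^{1/2}$,
the corresponding pieces of the data are $O(N^{-\infty})$ outside a fixed
compact set. Lemma~\ref{kernel} with $h=1/N$ therefore gives
\[
\|\chi u_N\|_{L^\infty}\le bN^{1/2},\qquad b=C(e^{-c|t|}+N_0^{-c/2}).
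\]
Let $v$ be the sum of these pieces. For $s>0$, the pieces with
$N\le c'(s/b)^2$ contribute at most $s/2$ to $|\chi v|$. By Chebyshev's
inequality,
\[
\|\chi v\|_{L^6}^6\le C\int_0^\infty s^3\sum_{N>c'(s/b)^2}\|u_N\|_{L^2}^2\,ds
\le Cb^4\sum_NN^2\|u_N\|_{L^2}^2\le Cb^4 .
\]
Taking $B$ large proves \eqref{L6}.
\end{proof}

\begin{proposition}\label{str}
For all $f\in\HH$,
\[
\|S_1(t)f\|_{L^4L^{12}(\R\times M)}+\|S_1(t)f\|_{L^5L^{10}(\R\times M)}
\le C\|f\|_\HH .
\]
\end{proposition}

\begin{proof}
The second norm interpolates between the first and $L^\infty L^6$, so we
consider the first. Put $u=S_1(t)f$. We use the following case of
\cite[Theorem 1.1]{BSS}: on a compact three-dimensional manifold with
boundary, Dirichlet waves with data in $H^1_0\times L^2$ are bounded in
$L^{7/2}L^{14}$ on unit time intervals. By finite speed of propagation the
same holds for $\chi u$.

Let $Tf=\chi u$. Then $TT^*$ is convolution in time with
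$K(t)=\chi\cos(t\sqrt P)P^{-1}\chi$. We claim that
\begin{equation}\label{TT}
\|K(t)\|_{L^{6/5}\to L^6}\le C\langle t\rangle^{-A}\quad\text{for every }A.
\end{equation}
Indeed, let $G\in L^{6/5}$ and cut $P^{-1}\chi G=v_0+v_1$, where $v_0$ is
compactly supported and $v_1$ vanishes on a large ball. Estimate \eqref{L6}
applies to $(v_0,0)$. Also $Pv_1\in L^2$ is compactly supported, and
$\partial_t\cos(t\sqrt P)v_1=-S_1(t)(0,Pv_1)$. Integrating \eqref{L6} from $t$
to $\pm\infty$, where $\cos(t\sqrt P)v_1$ tends weakly to zero, proves
\eqref{TT}.

Consider the block of $TT^*$ joining two unit time intervals at distance $k$.
It has norm $O(\langle k\rangle^{-A})$ from $L^1L^{6/5}$ to $L^\infty L^6$,
and norm $O(1)$ from $(L^{7/2}L^{14})'$ to $L^{7/2}L^{14}$. By interpolation
it has norm $O(\langle k\rangle^{-A/8})$ from $(L^4L^{12})'$ to $L^4L^{12}$.
Summing in $k$ bounds $\chi u$ in $L^4L^{12}$. Estimate \eqref{TT} also bounds
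$\chi u$ in $L^2L^6$.

Next let $a(r)$ be convex, zero for $r\le R_0+1$, with $a'=1$ for large $r$.
Then
\[
\frac d{dt}\int u_t\Big(\nabla a\cdot\nabla u+\frac12u\Delta a\Big)
=-\int\nabla^2a(\nabla u,\nabla u)+\frac14\int u^2\Delta^2a ,
\]
and $\Delta^2a$ is compactly supported. With the $L^2L^6$ bound this gives
$\iint a''|\partial_ru|^2\le C\|f\|_\HH^2$. Choose $\chi$ radial, equal to $1$
on $\{r\le R_0+1\}$, with $\chi'$ supported where $a''>0$. Then
$H=\Box((1-\chi)u)$ is supported in a fixed ball and is $O(\|f\|_\HH)$ in
$L^2L^2$. Cut $H$ into unit time intervals. By the strong Huygens principle,
the free waves generated by the pieces have supports of bounded overlap. The
Euclidean Strichartz estimate for each piece, summed in $\ell^4$, bounds
$(1-\chi)u$ in $L^4L^{12}$.
\end{proof}

Since $\|u^5\|_{L^1L^2}=\|u\|_{L^5L^{10}}^5$, Proposition~\ref{str} gives the
usual Cauchy theory by contraction. Solutions exist locally, are unique,
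depend continuously on the data and propagate at finite speed. If the
$L^5L^{10}$ norm is finite up to the maximal time in one direction, then the
solution is global and scatters in that direction, and solutions with nearby
data have uniformly bounded norm there. Small data have finite norm. Finally,
\begin{equation}\label{gron}
\|u\|_{L^5L^{10}(I)}\le L\ \Longrightarrow\
\sup_I\|\mathbf u\|_\HH+\|u\|_{L^4L^{12}\cap L^5L^{10}(I)}
\le C(L)\inf_I\|\mathbf u\|_\HH .
\end{equation}

\section{Proof of Theorem \ref{rigid}}

Let $\KK\subset\HH$ be the closure of the orbit. It is compact and invariant.
The solutions with data in $\KK$ are global and have the same energy, and
their restrictions to $[0,1]$ form a compact subset of $L^4L^{12}$. It
suffices to show that one of them is zero. Below, $u$ denotes any of these
solutions, and the constants are uniform on $\KK$. For $\tau\in\R$ set
\[
w=u(\cdot+\tau)-u,\qquad F=u^5-u(\cdot+\tau)^5 .
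\]
Then
\begin{equation}\label{diff}
(\partial_t^2+P)w=F,\quad |F|\le5\big(u^4+u(\cdot+\tau)^4\big)|w|,\quad
\|w(t)\|_{L^2}\le C|\tau| .
\end{equation}
There are five steps. The first three take place in the Euclidean region.

\step{Step 1: Regularity near infinity.}
We show that for some $R_1$
\begin{equation}\label{extreg}
\sup_t\|\nabla_{t,x}\partial_tu(t)\|_{L^2(|x|>R_1)}<\infty .
\end{equation}

Fix a small $\varepsilon>0$. By compactness, finite speed of propagation and
the small data theory in $\R^3$, for large $R$ the norm of $u$ in
$L^4L^{12}$ of each cone $\{|x|>R/2+|t-t_0|\}$ is at most $\varepsilon$. In
this step we replace $u$ by $R^{1/2}u(Rt,Rx)$, so that $R=1$. A bounded number
of these cones cover $D=\{|x|>\max(1,|t|-12)\}$. Hence
$\|u\|_{L^4L^{12}(D)}\le C\varepsilon$.

Let $Q_\rho=[-\rho,\rho]^3$ and
$q(\rho)=\sup_t\|\nabla_{t,x}w(t)\|_{L^2(\R^3\setminus Q_\rho)}$. We claim
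that for $1\le\rho<\rho+\delta\le2$,
\begin{equation}\label{iter}
q(\rho+\delta)\le C\varepsilon^2q(\rho)+C_\varepsilon\delta^{-p}|\tau| ,
\end{equation}
with $C$ and $p$ independent of $\varepsilon,\rho,\delta,\tau$. Choose
$\varepsilon$ with $C\varepsilon^2<2^{-p-1}$. Since $q$ is bounded, iterating
\eqref{iter} along $\rho=1+2^{-k}$ gives $q(2)\le C'|\tau|$, and
\eqref{extreg} follows.

To prove \eqref{iter}, put $Y=q(\rho)+\delta^{-1}|\tau|$. Let $v=\psi w$,
where $\psi$ is a cutoff at scale $\delta$ which vanishes on $Q_\rho$ and
equals $1$ outside $Q_{\rho+\delta/4}$. By \eqref{diff} and Sobolev's
inequality,
\begin{gather*}
\Box v=\psi F-2\operatorname{div}(w\nabla\psi)+w\Delta\psi,\\
\|\mathbf v(t)\|_\HH\le CY,\qquad
\|\psi F\|_{L^1L^2(D)}\le C\varepsilon^4Y .
\end{gather*}

Let $f=(f_0,f_1)$ be supported in $\{x_1>\rho+\delta/2,\ |x|<10\}$. The free
wave with data $f$ is $\operatorname{Re}e^{it|D|}z$, where
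$z=f_0-i|D|^{-1}f_1$. Write $1=m_+(\xi)+m_-(\xi)$, where $0\le m_\pm\le1$ are
homogeneous of degree zero, smooth at angular scale $\delta$, and supported in
$\{\pm\xi_1\le\delta|\xi|/128\}$. Let $f_\pm$ be the data of
$\operatorname{Re}e^{it|D|}m_\pm(D)z$. Fix a cutoff $\kappa$ equal to $1$ on
$\{|x|\le11\}$ and supported in $\{|x|<12\}$. Let $\varphi_\pm$ be the free
wave with data $\kappa f_\pm$. Then $f=\kappa f_++\kappa f_-$ and
$\|\kappa f_\pm\|_\HH\le C\|f\|_\HH$.

By the strong Huygens principle, $\varphi_\pm$ vanishes for $|x|<|t|-12$. It
therefore meets $Q_2$ only when $|t|\le16$. For $0\le\pm t\le16$,
$x\in Q_{\rho+\delta/4}$, $y\in\supp f$ and $\xi\in\supp m_\pm$, we have
\[
\partial_{\xi_1}\big((x-y)\cdot\xi+t|\xi|\big)\le-\delta/8 .
\]
Integration by parts in $\xi_1$ shows that the kernel of $e^{it|D|}m_\pm(D)$
is smooth there, with bounds polynomial in $1/\delta$. The data
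$(1-\kappa)f_\pm$ are smooth with such bounds, by pseudolocality. Hence
\[
\|\partial_t\varphi_\pm(t)\|_{H^1(Q_{\rho+\delta/4})}\le C\delta^{-p}\|f\|_\HH,
\qquad\pm t\ge0 ,
\]
where we allow $p$ to increase from line to line. The derivative of
$\langle\mathbf v,\boldsymbol\varphi_\pm\rangle_\HH$ is
$\int(\Box v)\partial_t\varphi_\pm$. This pairing tends to zero as
$t\to\pm\infty$, because the orbit of $\mathbf v$ is precompact. Integrating
over $\pm t>0$ and adding gives
\[
|\langle\mathbf v(0),f\rangle_\HH|
\le C(\varepsilon^4Y+\delta^{-p}|\tau|)\|f\|_\HH .
\]

Take $f=\theta^2\mathbf v(0)$, where $\theta$ is a cutoff at scale $\delta$
with the required support, equal to $1$ on
$\{x_1\ge\rho+\delta,\ |x|\le6\}$. Then $\|f\|_\HH\le CY$, and the left side
is $\|\theta\mathbf v(0)\|_\HH^2+O(\delta^{-2}\tau^2)$. The same argument
applies at every time and to all six faces of the cube. Thus the energy norm
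of $w$ on $\{|x|\le6\}\setminus Q_{\rho+\delta}$ is bounded by the right side
of \eqref{iter}.

For the remaining region we use \cite[Proposition 2.7]{DKM}: a free wave in
$\R^3$ keeps at least half of its energy in $\{|x|>|t|\}$, either for all
$t\ge0$ or for all $t\le0$. By Duhamel's formula and finite speed of
propagation, any $\tilde v$ with precompact orbit then satisfies
\[
\|\tilde{\mathbf v}(0)\|_\HH\le\sqrt2\,\|\Box\tilde v\|_{L^1L^2(|x|>|t|)} .
\]
Apply this to $\tilde v=\tilde\psi w$, where $\tilde\psi$ vanishes for $|x|<4$
and equals $1$ for $|x|>5$. The term $\tilde\psi F$ contributes
$C\varepsilon^4Y$. The commutator is supported in $\{4\le|x|\le5\}$, where $w$
has just been estimated, and only $|t|\le5$ matters. This proves \eqref{iter}.

Kato's inequality gives $-\Delta|u|\le|u_{tt}|$. So by \eqref{extreg}, $u$ is
bounded on $\{|x|>R_1+1\}$. Elliptic regularity then bounds $u(t)$ in $H^2$
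on unit balls in $\{|x|>R_1+2\}$. In particular $u$ is continuous there.

\step{Step 2: Pointwise decay.}
We show that for large $|x|$
\begin{equation}\label{point}
|u(t,x)|\le C|x|^{-3/4}.
\end{equation}
Let $A_k=\{2^k\le|y|\le2^{k+1}\}$ and $M_k=\sup_{\R\times A_k}|u|$. For a
point $(t,x)$ put $\tilde u(y)=u(t-|x-y|,y)$. The energy density on the graph
$s=t-|x-y|$ is $\frac12|\nabla\tilde u|^2+\frac16\tilde u^6$. The part of this
graph over a ball $B(y_0,|y_0|/8)$ lies in the domain of dependence of
$B(y_0,3|y_0|/8)$ at a suitable time. By the energy inequality and the
compactness of $\KK$,
\[
\|\nabla\tilde u\|_{L^2(A_k)}+\|\tilde u\|_{L^6(A_k)}\le\varepsilon_k,
\qquad\varepsilon_k\to0,
\]
uniformly in $(t,x)$. For $x\in A_j$, we deduce
\begin{equation}\label{shell}
\int_{A_k}\frac{|\tilde u|^5}{|x-y|}\,dy\le
\begin{cases}
C\varepsilon_k^4\min(1,2^{k-j})M_k&\text{for all large }k,\\
C2^{k/2-\max(j,k)}&\text{if }|k-j|\ge2 .
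\end{cases}
\end{equation}
This is H\"older's inequality when $|k-j|\ge2$. When $|k-j|\le1$, use
$\int\tilde u^4/|x-y|\le\|\tilde u\|_{L^6}^3\|\tilde u/|x-y|\|_{L^2}$ and
Hardy's inequality.

Let $v=\psi u$, where $\psi$ vanishes for $|x|<R_1+3$ and equals $1$ for large
$|x|$. Apply Duhamel's formula from time $t_0$ and let $t_0\to-\infty$. The
free term tends weakly to zero by compactness, so
\[
v(t,x)=\frac1{4\pi}\int\frac{(\Box v)(t-|x-y|,y)}{|x-y|}\,dy .
\]
The integral converges absolutely by \eqref{shell}. The commutator in $\Box v$
is compactly supported, and by \eqref{extreg} it is bounded in $L^2$ together
with its time derivative. It therefore contributes $O(1/|x|)$.

Using the second bound in \eqref{shell} whenever it applies, we get, for large
$j$,
\[
M_j\le C2^{-j/2}+\tfrac14\max_{|k-j|\le1}M_k .
\]
As $M_k$ is bounded, iteration gives $M_j\le C2^{-j/2}$. The first bound in
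\eqref{shell} gives, for any $\eta>0$ and a suitable $j_0$,
\[
M_j\le C_\eta2^{-j}+\eta\sum_{k\ge j_0}\min(1,2^{k-j})M_k,\qquad j\ge j_0 .
\]
For small $\eta$ the last operator is a contraction in both weighted norms
$\sup2^{j/2}|M_j|$ and $\sup2^{3j/4}|M_j|$. Iterating proves \eqref{point}.

\step{Step 3: Unique continuation from infinity.}
Let $\mu$ be an ergodic invariant probability measure on $\KK$. Let
$\mathfrak h\subset L^2(\KK,\mu)$ be the space of functions of mean zero. The
flow acts on $\mathfrak h$ by a unitary group $e^{itB}$, and $\ker B=0$ by
ergodicity. For large $|x|$, regard $u(0,x)$ as a function on $\KK$ and set
\[
W(x)=u(0,x)-\int u(0,x)\,d\mu,\qquad G(x)=u(0,x)^5-\int u(0,x)^5\,d\mu .
\]
By the equation, \eqref{extreg} and \eqref{point}, on some region $|x|>R_2$
we have
\begin{equation}\label{helm}
(\Delta+B^2)W=G,\qquad\|G(x)\|_{\mathfrak h}\le C|x|^{-3}\|W(x)\|_{\mathfrak h}.
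\end{equation}
The inequality holds because a function with Lipschitz constant $\ell$
multiplies standard deviations by at most $\ell$. Also $BW$ and $\nabla W$ are
square integrable in $x$. Define
$\|Z\|_N^2=\int|x|^{2N-2}\|Z(x)\|_{\mathfrak h}^2\,dx$.

\begin{lemma}\label{carl}
Suppose $Z\in L^2_{\rm loc}(\R^3;\mathfrak h)$ vanishes near $0$,
$BZ\in L^2$, and $(\Delta+B^2)Z=H$. For every integer $N\ge1$,
\[
\|Z\|_N\le\frac3N\,\big\||x|^2H\big\|_N .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Project onto spherical harmonics
of degree $l$ and onto the spectral subspace $1/n\le|B|\le n$. It suffices to
prove the inequality for these projections, since $\ker B=0$. Now $Z\in L^2$,
and $y=rZ$ satisfies
\[
y''+(B^2-l(l+1)r^{-2})y=rH .
\]
Thus $e=(\|y'\|^2+\|By\|^2)^{1/2}$ is square integrable and satisfies
$|e'|\le\|rH\|+C_{l,n}r^{-2}e$. Consequently
$e(r)\le C_{l,n}\int_r^\infty\|\rho H(\rho)\|\,d\rho$ for large $r$. Hardy's
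inequality gives $r^Ne\in L^2(dr)$.

Put $r=e^s$ and $z=r^{N+1/2}Z$. We have just shown that $z$, $z'$ and $e^sBz$
belong to $L^2(ds)$. This justifies the following computation, after a cutoff
in $s$. We have $r^{N+5/2}H=\mathcal Lz$, where
\[
\mathcal L=\mathcal S-2N\partial_s,\qquad
\mathcal S=\partial_s^2+N^2-(l+\tfrac12)^2+e^{2s}B^2 .
\]
Integration by parts gives
\[
\|\mathcal Lz\|^2=\|\mathcal Sz\|^2+4N^2\|z'\|^2+4N\|e^sBz\|^2 .
\]
Since $|N^2-(l+\frac12)^2|\ge N/2$, pairing $\mathcal Sz$ with $z$ yields
\[
\frac N2\|z\|^2\le\|\mathcal Sz\|\|z\|+\|z'\|^2+\|e^sBz\|^2
\le\|\mathcal Lz\|\|z\|+\frac1{4N}\|\mathcal Lz\|^2 .
\]
Hence $N\|z\|\le3\|\mathcal Lz\|$.
\end{proof}

Apply the lemma to $Z=\psi W$, where $\psi$ vanishes for $|x|\le R_2$ and
equals $1$ for $|x|\ge R_3=R_2+1$. By \eqref{helm},
\[
\|Z\|_N\le\frac CN\big(\|Z\|_{N-1}+R_3^N\big).
\]
The norm $\|Z\|_0$ is finite by \eqref{point}, so all the $\|Z\|_N$ are
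finite. For large $N$ we absorb the first term on the right and obtain
$\|Z\|_N\le R_3^N$. Letting $N\to\infty$ shows that $W=0$ for $|x|>R_3$.

The support of $\mu$ is invariant under the flow. Therefore any solution with
data in $\supp\mu$ is independent of $t$ for $|x|>R_3$. We fix such a solution
$u$ from now on.

\step{Step 4: Regularity in the interior.}
The following lemma is where the geometry enters.

\begin{lemma}\label{slave}
Let $\mathbf v\in C(\R;\HH)$ be bounded and supported in $\{|x|\le R_3\}$, and
let $H=(\partial_t^2+P)v$. For every $k\ge1$,
\[
\sup_t\|\mathbf v\|_\HH\le\sup_t\|H\|_{L^1([t,t+k];L^2)}
+\frac Ck\sup_t\Big(\|H(t)\|_{L^{6/5}}+\|H_t\|_{L^1([t,t+1];L^{6/5})}\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi=S_1(t)\mathbf v(0)$. By Proposition~\ref{six},
$\langle\mathbf v(t),\boldsymbol\varphi(t)\rangle_\HH\to0$. Hence
\[
\|\mathbf v(0)\|_\HH^2=-\int_0^k\!\!\int H\varphi_t+\int H(k)\varphi(k)
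+\int_k^\infty\!\!\int H_t\varphi .
\]
Use energy conservation in the first term and \eqref{L6} with $A=2$ in the
others. Then translate in time.
\end{proof}

We apply this to $w$ from \eqref{diff}. Put $q=\sup_t\|\mathbf w\|_\HH$. On
unit time intervals $\|F\|_{L^1L^2}\le Cq$, and so $\|w\|_{L^4L^{12}}\le Cq$.
Moreover
\[
F_t=-5u(\cdot+\tau)^4w_t-5\big(u(\cdot+\tau)^4-u^4\big)u_t .
\]
By H\"older's inequality, the last term in Lemma~\ref{slave} is at most
$Cq/k$. Fix $k$ so that this is at most $q/4$. By compactness,
$u^4\mathbf 1_{|u|>\Lambda}\to0$ in $L^1([t,t+k];L^3)$ as $\Lambda\to\infty$,
uniformly in $t$. For large $\Lambda$, \eqref{diff} therefore bounds the first
term by $q/4+C|\tau|$. We conclude that $q\le C|\tau|$.

Thus $u_t\in L^\infty\dot H^1$ and $u_{tt}\in L^\infty L^2$. Let
$M_0=\{|x|\le R_3+1\}$. As in Step 1, Kato's inequality and elliptic
regularity show that $u$ is bounded on $M_0$, and then that
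$u\in L^\infty H^2(M_0)$.

\step{Step 5: Analyticity in time.}
Let $X$ be the space with norm
$\sum_{j=0}^2\|\partial_t^jv\|_{L^\infty(\R;H^{2-j}(M_0))}$. It is an algebra,
and we multiply the norm by a constant to make it submultiplicative. By
Step~4, $u\in X$.

Suppose $v\in X$ satisfies the Dirichlet condition, is supported in
$\{|x|\le R_3\}$, and $H=(\partial_t^2+P)v\in X$. Apply Lemma~\ref{slave} to
$v$ and to $v_t$, and use elliptic regularity. For every $\eta>0$ we obtain
\begin{equation}\label{X}
\|v\|_X\le\eta\|H\|_X+C_\eta\big(\|H\|_{L^\infty L^2}+\|H_t\|_{L^\infty L^2}\big).
\end{equation}
Let $\mathsf D$ be the difference quotient in time with step $\tau$, and set
$a_n=\|\mathsf D^nu\|_X$. For $n\ge1$, \eqref{X} applies to $v=\mathsf D^nu$
and gives
\[
a_n\le\eta\|\mathsf D^n(u^5)\|_X+C_\eta\|\mathsf D^{n-1}(u^5)\|_X .
\]
The norm of $X$ is invariant under time translations, so the Leibniz
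inequality holds for $\mathsf D$. For the formal series
$\mathcal A(z)=\sum a_nz^n/n!$ we get, coefficient by coefficient,
\[
\mathcal A'\le5\eta\mathcal A^4\mathcal A'+C_\eta\mathcal A^5 .
\]
Fix $\eta$ with $5\eta a_0^4\le\frac12$. By induction, $\mathcal A$ is
majorized by the analytic solution of
$\mathcal B'=C_\eta\mathcal B^5/(1-5\eta\mathcal B^4)$, $\mathcal B(0)=a_0$.
Hence $a_n\le C^{n+1}n!$ uniformly in $\tau$, and so
$\|\partial_t^nu\|_X\le C^{n+1}n!$.

It follows that $t\mapsto u(t)\in H^2(M_0)$ extends holomorphically to a strip
about $\R$. For $t_0\in\R$ and small $|s|$, the function
$v(s,x)=u_t(t_0+is,x)$ solves the elliptic equation
\[
(\partial_s^2+\Delta_g)v=5u(t_0+is,x)^4v .
\]
The potential is bounded, and $v=0$ for $|x|>R_3$. Since $M_0$ is connected,
Aronszajn's unique continuation theorem \cite{Ar} gives $v=0$. Thus $u$ is
stationary. Multiplying $Pu+u^5=0$ by $u$ and integrating gives $u=0$. \qed

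\section{Proof of Theorem \ref{scat}}\label{reduction}

We show that a failure of Theorem~\ref{scat} produces a non-zero solution with
precompact orbit. We pass to subsequences without comment.

\subsection{Concentrating linear waves}

A \emph{frame} is a sequence $(t_n,x_n,\lambda_n)$ in
$\R\times M\times(0,\infty)$. Two frames are \emph{equivalent} if
\[
|\log(\lambda_n/\lambda_n')|+\big(|t_n-t_n'|+\dist(x_n,x_n')\big)/\lambda_n
\]
is bounded, and \emph{orthogonal} if it tends to infinity. Up to equivalence
there are three types. Each has a model space $M_\infty$, and maps $T_n$
defined on test functions supported in the interior of $M_\infty$.
\begin{itemize}
\item[(0)] $\lambda_n=1$ and $x_n$ is constant. Here $M_\infty=M$ and $T_n$ is
the identity.
\item[(E)] $x_n$ lies in the Euclidean region and $\lambda_n+|x_n|\to\infty$.
Here $M_\infty=\R^3$ and
$T_nv=(1-\chi)\lambda_n^{-1/2}v((x-x_n)/\lambda_n)$, where the fixed cutoff
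$\chi$ equals $1$ near $\{|x|\le R_0\}$.
\item[(C)] $\lambda_n\to0$ and $x_n\to x$. Take normal coordinates at $x$, or
boundary normal coordinates if $x\in\partial M$, and let $T_n$ be the same
rescaling without the cutoff. Either $\dist(x_n,\partial M)/\lambda_n\to\infty$
and $M_\infty=\R^3$, or $x_n\in\partial M$ and $M_\infty$ is a half-space.
\end{itemize}
Velocities are rescaled with the factor $\lambda_n^{-3/2}$, and time by
$t=t_n+\lambda_ns$. We write $\HH_\infty$ and $S_\infty$ for the energy space
and the Dirichlet wave group of the model. Then
$\|T_nf\|_\HH\to\|f\|_{\HH_\infty}$.

A bounded sequence $f_n\in\HH$ converges \emph{weakly in the frame} to $f$ if
$\langle f_n,T_nf'\rangle\to\langle f,f'\rangle$ for all test data $f'$. It
converges \emph{strongly} if the norms converge as well. One may pass to the
limit in the weak form of the wave equation, by Rellich's theorem in the
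nonlinear case. So weak limits of solutions of bounded energy are solutions on
$M_\infty$. By energy conservation, $S(\lambda_ns)T_nf$ converges strongly to
$S_\infty(s)f$, locally uniformly in $s$.

We also use the refined Sobolev inequality of \cite{GMO}. After a partition of
unity and extension by zero across $\partial M$, it states that
\begin{equation}\label{inv}
\limsup\|v_n\|_{L^6}\le C\big(\limsup\|\nabla v_n\|_{L^2}\big)^{1/3}
\big(\sup\|V\|_{L^6}\big)^{2/3},
\end{equation}
where $V$ ranges over the weak limits of subsequences of $v_n$ in all choices
of $(x_n,\lambda_n)$.

\begin{lemma}\label{orth}
For orthogonal frames and test data $f,f'$,
\begin{equation}\label{ip}
\langle S(-t_n)T_nf,S(-t_n')T_n'f'\rangle_\HH\to0 .
\end{equation}
For any frame and any test data $f$,
\begin{equation}\label{ext}
\lim_{K\to\infty}\limsup_{n\to\infty}\sup_{|t|\ge K\lambda_n}
\|S_1(t)T_nf\|_{L^6}=0 .
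\end{equation}
\end{lemma}

\begin{proof}
If \eqref{ext} failed, \eqref{inv} would give a non-zero weak limit in an
orthogonal frame. So it suffices to prove \eqref{ip}.

The functions $\langle S(\lambda_ns)T_nf,T_nf\rangle$ converge to
$\langle S_\infty(s)f,f\rangle$. By L\'evy's continuity theorem, the spectral
measures of $T_nf$, rescaled by $\lambda_n$, converge to a measure with no
atom at zero. This proves \eqref{ip} when
$|\log(\lambda_n/\lambda_n')|\to\infty$. So assume $\lambda_n=\lambda_n'$, and
put $\tau_n=t_n'-t_n$. If $\tau_n/\lambda_n$ is bounded, \eqref{ip} follows
from strong convergence and disjointness of supports.

By time reversal we are left with $\tau_n/\lambda_n\to+\infty$. We must show
that the weak limit $\Phi$ of $\varphi=S_1(t)T_nf$ in the frame
$(\tau_n,x_n',\lambda_n)$ is zero. For two frames of type (0) this holds
because $S(t)\to0$ weakly.

\step{Case 1: One frame is of type \textup{(E)}.}
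By symmetry, let it be the first. Let $\varphi^0$ be the free wave in $\R^3$
whose data are the rescaling of $f$. Then $(1-\chi)\varphi^0$ has data $T_nf$
and solves the wave equation on $M$ with source $H=[\Delta,\chi]\varphi^0$.

Suppose $\lambda_n\ge c>0$. Then $H$ is supported in a time interval of length
$O(\lambda_n)$, and
$|\partial_t^jH|\le C\lambda_n^{-1/2-j}\langle x_n/\lambda_n\rangle^{-1}$. So
$H\to0$ in $L^\infty\dot H^{-1}$ and $H_t\to0$ in $L^1\dot H^{-1}$. Suppose
instead $\lambda_n\to0$. Then $\varphi^0$ crosses $\supp\chi$ in a time $O(1)$
with local energy $O(|x_n|^{-2})$, so $H\to0$ in $L^1L^2$.

In both situations $\varphi-(1-\chi)\varphi^0\to0$ in energy, uniformly in
time. (In the first, integrate $\iint H\partial_t(\cdot)$ by parts in $t$ in
the energy identity.) Free waves decay in $L^6$, so $\Phi=0$.

\step{Case 2: Both frames are of type \textup{(C)}.}
Let $x_n\to x$ and $x_n'\to x'$. If $\tau_n\to\infty$, then $\Phi=0$ by
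\eqref{L6}. So let $\tau_n\to\tau<\infty$. We first describe $\varphi$ for
small times.

Work in the coordinates at $x$, and extend $\varphi$ by odd reflection if
$x\in\partial M$. The equation becomes
$\varrho\varphi_{tt}=\operatorname{div}(a\nabla\varphi)$ with Lipschitz
coefficients. The data consist of at most two bumps of radius $O(\lambda_n)$,
which we treat separately. For one bump, make an affine change of variables so
that it is centred at $y=0$, with $\varrho(0)=1$ and $a(0)=I$. The wave is
supported in $|y|\le t+C(\lambda_n+t^2)$. Conservation of the
$L^2\times\dot H^{-1}$ norm gives $\|\varphi(t)\|_{L^2}\le C\lambda_n$. With
$e$ the energy density,
\[
\frac d{dt}\int\big(te+\varrho\varphi_t(y\cdot\nabla\varphi+\varphi)\big)\,dy
=O(t+\lambda_n).
\]
Let $\nabla^\perp$ be the angular part of the gradient. Integrate in time and
use
\[
\varphi_t^2+|\nabla\varphi|^2+\frac2t\varphi_t\,y\cdot\nabla\varphi
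=\Big(\varphi_t+\frac{y\cdot\nabla\varphi}t\Big)^2
+\Big(1-\frac{|y|^2}{t^2}\Big)|\nabla\varphi|^2
+\frac{|y|^2}{t^2}|\nabla^\perp\varphi|^2 .
\]
For $\lambda_n\le t\le\delta_0$, with $\delta_0$ small, this gives
\begin{equation}\label{dil}
\int\Big(\varphi_t+\frac{y\cdot\nabla\varphi}t\Big)^2+\int_{|y|<t/2}e
+\int_{|y|>t/2}|\nabla^\perp\varphi|^2\le C\Big(\frac{\lambda_n}t+t\Big).
\end{equation}

Suppose $\tau=0$. By finite speed of propagation we may assume that $x_n'$ has
coordinates $y_n$ with $y_n/\tau_n\to\nu$, $|\nu|\le1$. By \eqref{dil}, the
limit of each bump satisfies $\Phi_s+\nu\cdot\nabla\Phi=0$. It is also a free
wave of finite energy. Its Fourier transform is thus supported in the null set
$\{|\xi|=|\nu\cdot\xi|\}$, and $\Phi=0$.

Suppose $\tau>0$. Let $Z\subset S^2$ consist of the directions $\omega$ with
$\gamma_{x,\omega}(\tau)=x'$. If $x\in\partial M$, add their reflections and
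all tangent directions. The set $Z$ is closed, and it has measure zero by
\eqref{focus}.

Let $b_0$ be smooth on $S^2$, with $0\le b_0\le1$ and $b_0=1$ near $Z$. Let
$b(t,y)$ be smooth, homogeneous of degree zero, and equal to $b_0(y/|y|)$ for
$|y|\ge t/2$. The local energy identity and \eqref{dil} give
\[
\Big|\frac d{dt}\int be\,dy\Big|\le\frac Ct\Big(\frac{\lambda_n}t+t\Big)^{1/2}.
\]
So $\int be$ changes by $O(K^{-1/2}+\delta^{1/2})$ between $t=K\lambda_n$ and
$t=\delta$. As $n\to\infty$ and then $K\to\infty$, its value at $K\lambda_n$
tends to $\int_{S^2}b_0\,\sigma$. Here $\sigma\in L^1(S^2)$ is the angular
density of the energy radiated by the limiting free wave. Given
$\varepsilon>0$, we can therefore choose $b_0$, and then any sufficiently
small $\delta<\tau$, so that for large $n$ the energy of $\varphi(\delta)$ in
$\{|y|<\delta/2\}\cup\{b_0(y/|y|)=1\}$ is at most $\varepsilon^2$.

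It follows that there is a cutoff $\theta$ with
$\|(1-\theta)\boldsymbol\varphi(\delta)\|_\HH\le C\varepsilon$ for large $n$,
which vanishes for $|y|<\delta/4$ and for $y/|y|$ in a neighbourhood of $Z$
independent of $\delta$. Its support lies in the interior of $M$. Let
$\varphi^\theta$ be the linear wave with data
$\theta\boldsymbol\varphi(\delta)$ at time $\delta$.

We use the propagation theorem of \cite{Le,BuG}: the support of the microlocal
defect measure of a weakly null sequence of Dirichlet waves of bounded energy
is a union of generalized bicharacteristics. For $\varphi$, these all pass
over $x$ at time $0$, by finite speed of propagation. By Egorov's theorem in
the interior, those for $\varphi^\theta$ are among them, and they lie over
$\supp\theta$ at time $\delta$. Since
$\gamma_{x,\omega}(\delta)=\delta\omega+O(\delta^{3/2})$, their initial
directions are not in $Z$ if $\delta$ is small. So none of them reaches $x'$
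at time $\tau$, and $\varphi^\theta\to0$ in energy near $(\tau,x')$. Thus the
energy norm of $\Phi$ is $O(\varepsilon)$, and $\Phi=0$.
\end{proof}

\subsection{The minimal solution}

Let $\Lambda(E)$ be the supremum of $\|u\|_{L^5L^{10}(I)}$ over all solutions
of energy at most $E$ on compact intervals $I$. Theorem~\ref{scat} follows
from the Cauchy theory once we know that $\Lambda(E)<\infty$ for all $E$. For
$M=\R^3$ this is \cite[Corollary 2]{BG}, and for a half-space it follows by
odd reflection. Suppose it is false for $M$, and let
$E_c=\sup\{E:\Lambda(E)<\infty\}\in(0,\infty)$.

\begin{proposition}\label{PS}
Let $u_n$ be solutions with $\limsup E(u_n)\le E_c$, whose $L^5L^{10}$ norms
tend to infinity on both sides of $t=0$. Then a subsequence of
$\mathbf u_n(0)$ converges in $\HH$.
\end{proposition}

\begin{proof}
Let $\mathbf u_n(0)\rightharpoonup f_*$. It suffices to show that
$E(f_*)\ge E_c-\eta$ for every small $\eta>0$. Fix $\eta$, and let $L$ be
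large depending on $\eta$. Choose $a_n<0<b_n$ so that $u_n$ has $L^5L^{10}$
norm $L$ on each of $[a_n,0]$ and $[0,b_n]$. Continue $u_n$ outside
$I_n=[a_n,b_n]$ as a linear wave. Its norm in $L^4L^{12}(\R\times M)$ is at
most $C(L)$.

\step{Step 1: Profiles and their energies.}
Take a frame with $t_n\in I_n$, and let $J$ be the limit of
$(I_n-t_n)/\lambda_n$. The weak limit $U$ of $u_n$ solves \eqref{nlw} on
$J\times M_\infty$ and the linear equation outside $J$. It has energy
$E(U)\le E_c$ on $J$, and $L^5L^{10}$ norm at most $2L$ there. So it scatters
in both directions, and $U\in C_0(\R;L^6)$. Let $U_-\in\HH_\infty$ be its
scattering data at $-\infty$. We claim that for test data $f$
\begin{equation}\label{incoming}
\langle\mathbf u_n(a_n),S(a_n-t_n)T_nf\rangle\to\langle U_-,f\rangle .
\end{equation}

Let $\varphi=S_1(t-t_n)T_nf$. The pairing
$\langle\mathbf u_n,\boldsymbol\varphi\rangle_\HH$ is constant for $t\le a_n$.
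On $I_n$,
\[
\frac d{dt}\Big(\langle\mathbf u_n,\boldsymbol\varphi\rangle_\HH
+\int u_n^5\varphi\Big)=5\int u_n^4\,\partial_tu_n\,\varphi .
\]
So the change in the pairing up to time $t_n-K\lambda_n$ is at most
\[
C\big(\|u_n\|_{L^\infty L^6}^5
+\|u_n\|_{L^4L^{12}}^4\|\partial_tu_n\|_{L^\infty L^2}\big)
\sup_{t\le t_n-K\lambda_n}\|\varphi(t)\|_{L^6}.
\]
At that time the pairing tends to
$\langle\mathbf U(-K),S_\infty(-K)f\rangle$. Letting $K\to\infty$ and using
\eqref{ext} proves \eqref{incoming}.

For pairwise orthogonal frames with profiles $U^j$, \eqref{ip},
\eqref{incoming} and Bessel's inequality give
\begin{equation}\label{bessel}
\frac12\sum_j\|U^j_-\|^2\le\limsup\frac12\|\mathbf u_n(a_n)\|_\HH^2
\le E_c-\frac16\liminf\|u_n(a_n)\|_{L^6}^6 .
\end{equation}
Also $E(U^j)=\frac12\|U_-^j\|^2+\frac16\|U^j(\inf J^j)\|_{L^6}^6$, where the
last term is zero if $\inf J^j=-\infty$. By lower semicontinuity of the $L^6$
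norm, for each $k$,
\begin{equation}\label{rest}
E(U^k)+\frac12\sum_{j\ne k}\|U_-^j\|^2\le E_c .
\end{equation}

\step{Step 2: The profiles control the Strichartz norm.}
Given $\varepsilon>0$, select pairwise orthogonal frames with
$\|U^j_-\|\ge\varepsilon$ for as long as possible. By \eqref{bessel} the
process stops. Choose space-time test functions $W^j$ within distance
$\varepsilon$ of $U^j$ in $L^\infty L^6\cap L^4L^{12}$, with
$\|\nabla W^j\|_{L^\infty L^2}\le C\|\nabla U^j\|_{L^\infty L^2}$. Put
$r_n=u_n-\sum_jT_n^jW^j$.

The frames are orthogonal, so the cross terms in the norms of this sum tend to
zero. By \eqref{gron} and \eqref{bessel}, for large $n$ the norm of $r_n$ in
$L^\infty\dot H^1\cap L^4L^{12}$ is at most $C(L)$, independently of
$\varepsilon$. In any frame with $t_n\in I_n$, the weak limit of $r_n(t_n)$
has $L^6$ norm at most $C(L)\varepsilon$. Indeed, if the frame is equivalent
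to the $j$th, the limit is a rescaled value of $U^j-W^j$. Otherwise it is a
value of a profile with $\|U_-\|<\varepsilon$.

By \eqref{inv} and interpolation,
$\limsup\|r_n\|_{L^5L^{10}(I_n)}\le C(L)\varepsilon^{2/15}$. Fix $\varepsilon$
so that this is at most $1$. Let $I_n'$ be either half of $I_n$, and let
$\tilde J^j\subset J^j$ be the limit of $(I_n'-t_n^j)/\lambda_n^j$, which may
be empty. Using orthogonality again,
\begin{equation}\label{sum}
L\le1+\Big(\sum_j\big(\|U^j\|_{L^5L^{10}(\tilde J^j)}
+C\|U^j_-\|\big)^5\Big)^{1/5},
\end{equation}
with $C$ independent of $L$.

\step{Step 3: One profile carries almost all the energy.}
Call $U^j$ \emph{large} if it is of type (0) and $E(U^j)>E_c-\eta$. A profile
which is not large has $L^5L^{10}$ norm on $J^j$ bounded in terms of $\eta$.
This follows from the Euclidean theorem for types (E) and (C), and from
$\Lambda(E_c-\eta)<\infty$ for type (0). By \eqref{gron} its norm is at most
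$C(\eta)\|U^j_-\|$. By \eqref{bessel}, the sum in \eqref{sum} is then at most
$C(\eta)$ unless some large profile has non-empty $\tilde J^j$. We take $L$ so
large that this is impossible.

By \eqref{rest} there is at most one large profile when $\eta$ is small. So
the same profile has non-empty $\tilde J^j$ for both halves of $I_n$. This
means that its times $t_n^j$ are bounded. Hence $f_*$ is the value of this
profile at a time in $J^j$, and $E(f_*)>E_c-\eta$.
\end{proof}

By the definition of $E_c$ there are solutions as in Proposition~\ref{PS}. Let
$u_c$ be the maximal solution whose data are the limit of $\mathbf u_n(0)$. By
stability, $u_c$ has infinite $L^5L^{10}$ norm in both time directions. In
particular $u_c\ne0$. Applying Proposition~\ref{PS} to time translates of
$u_c$ shows that its orbit is precompact. The local existence time is bounded
below on compact subsets of $\HH$, so $u_c$ is global. This contradicts
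Theorem~\ref{rigid}. \qed

\end{document}
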